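# Katok's conjecture on cohomology-free flows in the tame and real-analytic categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Katok conjectured that a cohomology-free (equivalently, parameter rigid) flow on a closed manifold is conjugate to a Diophantine linear flow on a torus. We prove this in every dimension when the cohomological equation is solvable with a finite, or even sublinear, loss of derivatives. We also prove the real-analytic version of the conjecture, with no additional hypothesis. The same results hold for diffeomorphisms. Finally, we show that every smooth cohomology-free flow has zero topological entropy.

## 1. Introduction

Let $M$ be a closed connected $n$-manifold and $X$ a vector field on $M$ with flow $\varphi_t$. For $r\in\{\infty,\omega\}$, call $X$ **$C^r$-cohomology-free** if $M$ and $X$ are $C^r$ and for every $f\in C^r(M)$ there are $u\in C^r(M)$ and a constant $c$ with
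$$Xu=f-c.$$

Maruhashi [Mar] proved that a locally free action of a simply connected nilpotent Lie group with a dense orbit is parameter rigid if and only if every real cocycle is cohomologous to a constant. Which actions have this property is unknown even for the group $\mathbb R$, where it says that the generator is $C^\infty$-cohomology-free [MM, As]. The only known examples are the constant fields $\omega$ on $\mathbb T^n$ that are *Diophantine*: $|k\cdot\omega|\ge c|k|^{-\tau}$ for all $k\in\mathbb Z^n\setminus\{0\}$.

**Conjecture** (Katok [Ka]). *Every $C^\infty$-cohomology-free vector field is smoothly conjugate to a constant Diophantine field on a torus.*

This is equivalent to the 1973 conjecture of Greenfield and Wallach on globally hypoelliptic vector fields [GW, CC, Fo].

### Previous results

F. and J. Rodriguez Hertz [RR] showed that a cohomology-free flow fibres over a Diophantine flow on a torus of dimension $b_1(M)$. The conjecture itself is known in the following cases:

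- surfaces, and Killing fields [GW];
- dimension three, by Forni, Kocsard and Matsumoto [Fo, Ko, Mat], using Taubes's proof of the Weinstein conjecture;
- tori [CC], nilmanifolds, and manifolds with $b_1\ge n-1$ [Sa];
- homogeneous flows and partially hyperbolic flows [FFR].

For diffeomorphisms, see [LS, dS, FFR]. Each of these cases restricts the dimension, the topology, or the type of dynamics. Avila, Fayad and Kocsard [AFK] showed that approximate solvability of the equation does not force $M$ to be a torus.

### New results

A cohomology-free flow preserves a unique probability measure $\mu$ (see §2). Let $Gf$ be the solution of $Xu=f-\mu(f)$ with mean zero. In the smooth case $G$ is continuous on $C^\infty(M)$. So for every $k$ there is a least integer $\ell(k)\ge0$ such that
$$\|Gf\|_{C^k}\le C_k\|f\|_{C^{k+\ell(k)}}\qquad\text{for all } f\in C^\infty(M).$$
The operator $G$ is *tame* [Ha] if $\ell$ is bounded. This is the form of solvability used in KAM and Nash–Moser theory.

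Let $\Pi_t(x)$ be the map induced by $D\varphi_t(x)$ on the normal bundle $TM/\mathbb RX$, and put
$$D(T)=\sup\{\|\Pi_t(x)\|:\ x\in M,\ |t|\le T\}.$$

**Theorem A.** *For a $C^\infty$-cohomology-free vector field $X$ the following are equivalent.*

1. *$X$ is smoothly conjugate to a constant Diophantine field on $\mathbb T^n$.*
2. *$G$ is tame.*
3. *$\liminf_{k\to\infty}\ell(k)/k=0$.*
4. *$\liminf_{T\to\infty}\log D(T)/\log T=0$.*

In the analytic category no estimate needs to be assumed.

**Theorem B.** *A vector field is $C^\omega$-cohomology-free if and only if it is analytically conjugate to a constant field $\omega$ on $\mathbb T^n$ such that, for every $\epsilon>0$, there is $c_\epsilon>0$ with $|k\cdot\omega|\ge c_\epsilon e^{-\epsilon|k|}$ for all $k\in\mathbb Z^n\setminus\{0\}$.*

**Corollary C.**

(a) *Let $M$ be orientable and $X$ smooth. Suppose $X$ is globally hypoelliptic with finite loss: there is $r$ such that, for all large $s$, every distribution $U$ with $\mathcal L_XU\in H^s$ lies in $H^{s-r}$. Then $X$ is smoothly conjugate to a constant Diophantine field on $\mathbb T^n$.*

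(b) *Let $F$ be a smooth diffeomorphism of $M$. Suppose $u\circ F-u=f-c$ has a smooth solution for every smooth $f$, with $\|u\|_{C^k}\le C_k\|f\|_{C^{k+r}}$ for a fixed $r$ and all $k$. Then $F$ is smoothly conjugate to a Diophantine translation of a torus. If instead $F$ is analytic and the equation has an analytic solution for every analytic $f$, then $F$ is analytically conjugate to a translation of a torus.*

**Theorem D.** *For every $C^\infty$-cohomology-free flow there is $C$ such that every $(T,\epsilon)$-separated set has at most $C(T/\epsilon)^C$ points, for $T\ge1$ and $0<\epsilon\le1$. In particular the topological entropy is zero.*

We do not prove the $C^\infty$ conjecture without a condition on the loss of derivatives. Our results show that a counterexample would have polynomial orbit complexity, and would satisfy $\ell(k)\ge\delta k$ and $D(T)\ge T^\delta$ for some $\delta>0$ and all large $k$ and $T$.

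### Outline

If $D(T)$ is large, then at some point one transverse direction is strongly contracted in the future and another in the past. The cohomological equation writes the orbit integral of a wave packet at that point as a sum of two functions, each slowly varying in one of the two directions. A mixed finite difference of high order shows that this is impossible (§3).

Slow transverse growth does not control the shear along orbits. In §4 we remove the shear by a time change. This step is a quantitative relative of Carrière's theorem on Riemannian flows [Ca], and uses an approximate form of Hölder's theorem on ordered groups. In §5 a version of Wiener's lemma shows that the eigenfunctions constructed in [RR] separate points.

## 2. Preliminaries

Let $X$ be $C^r$-cohomology-free. Fix a $C^r$ embedding $M\subset\mathbb R^d$, using the Morrey–Grauert theorem if $r=\omega$. Give $M$ the induced Riemannian metric. Constants $C,c>0$ may change from line to line and never depend on the large parameter $T$.

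Let $m$ be the Riemannian density and write $\operatorname{div}_mX=Xu+c$. Then $X$ has constant divergence for $e^{-u}m$, and this constant must be zero. Let $\mu$ be this invariant density, normalized.

The constant in $Xu=f-c$ is the mean of $f$ for every invariant probability measure. Since $C^r(M)$ is dense in $C^0(M)$, the flow is uniquely ergodic. Since $\mu$ has full support, the flow is minimal. Hence $G$ is well defined, and for $r=\infty$ it is continuous by the closed graph theorem. It satisfies
$$\int_a^bf(\varphi_tx)\,dt=Gf(\varphi_bx)-Gf(\varphi_ax)+(b-a)\mu(f).\tag{1}$$

All the theorems are immediate for $n=1$, so assume $n\ge2$. Then there are no fixed points or periodic orbits.

Invariance of $\mu$ gives $C^{-1}\le|\det\Pi_t|\le C$. Fix a smooth $1$-form $\alpha$ with $\alpha(X)=1$ and put
$$\sigma_s=\varphi_s^*\alpha-\alpha=\int_0^s\varphi_t^*(\iota_Xd\alpha)\,dt.$$
The form $\iota_Xd\alpha$ vanishes on $X$. Therefore, for $|s|\le T$ and $T\ge1$,
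$$\sigma_s(X)=0,\qquad|\partial_s\sigma_s|\le CD(T),\qquad\|D\varphi_s\|\le CTD(T).\tag{2}$$

For each $x\in M$ fix a $C^r$ flow box $\kappa_x(t,w)$ with $\kappa_x(0,0)=x$ and $X=\partial_t$. It is defined for $(t,w)\in\mathbb R\times\mathbb R^{n-1}$ with $|t|,|w|<r_0$, where $r_0\le\frac12$. We take these charts to be translates of finitely many, so all estimates on them are uniform.

Let
$$\mathcal E(L)=\sup\Big\{\Big|\frac1L\int_0^Lg(\varphi_tx)\,dt-\mu(g)\Big|:\ x\in M,\ \operatorname{Lip}(g)\le1\Big\}.$$
Unique ergodicity and the Arzelà–Ascoli theorem give $\mathcal E(L)\to0$. Testing on $g=\max(\delta-d(\cdot,y),0)$ shows that every orbit segment of duration $L$ is $\delta(L)$-dense, where
$$\delta(L)=C\,\mathcal E(L)^{1/(n+1)}.$$

**Lemma 1.** *Let $r=\infty$.*

(a) *There is $B\ge1$ such that $d(\varphi_tx,x)\ge c\min(|t|,|t|^{-B})$ for all $x$ and $t$.*

(b) *$\mathcal E(L)\le CL^{-c}$ for $L\ge1$.*

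(c) *For $T\ge1$ and $|t|\le T$, the derivatives of $\varphi_t$ of order $j\ge1$, read in the charts, are at most $C_j(TD(T))^{3j}$.*

*Proof.* (a) For $|t|\le1$ use compactness and the absence of fixed and periodic points. By symmetry it remains to treat $t\ge1$.

The $\epsilon$-neighbourhood of $\varphi_{[0,t]}x$ has volume at most $Ct\epsilon$. So this segment misses some ball of radius $\epsilon=c/t$. Take $f\ge0$ supported in that ball, with $\mu(f)\ge c\epsilon^n$ and $\|f\|_{C^k}\le C_k\epsilon^{-k}$. Then (1) gives
$$ct\epsilon^n\le C\epsilon^{-1-\ell(1)}d(\varphi_tx,x).$$

(b) Mollify $g$ at scale $\epsilon$ and apply (1). This gives $\mathcal E(L)\le C\epsilon+C\epsilon^{-\ell(0)}/L$. Optimize in $\epsilon$.

(c) Write $\varphi_t=F_J\circ\dots\circ F_1$, where $J\le2T$ and each $F_i$ is a time-$t/J$ map, with $|t/J|\le1$, read in charts. Put $g_i=F_i\circ\dots\circ F_1$. For $j\ge2$ the chain rule gives
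$$D^jg_J=\sum_iD(F_J\circ\dots\circ F_{i+1})\,R_i.$$
Here $R_i$ is a sum of boundedly many terms $D^pF_i(D^{j_1}g_{i-1},\dots,D^{j_p}g_{i-1})$ with $p\ge2$ and $j_1+\dots+j_p=j$. With $D_1=CTD(T)$, induction on $j$ using (2) gives $|D^jg_i|\le C_jD_1(TD_1^2)^{j-1}$. ∎

**Proof of Theorem D.** Put $\rho=c_1\epsilon T^{-B-1}$ with $c_1$ small. Suppose that
$$d(x,x')+d(\varphi_Tx,\varphi_Tx')\le\rho^{\ell(1)+3}.$$

For an integer $j\in[0,T]$, let $f\ge0$ be a standard bump function supported in $B(\varphi_jx,\rho)$ and equal to $1$ on the ball of half the radius. Its integral along $\varphi_{[0,T]}x$ is at least $c\rho$. By (1), its integral along $\varphi_{[0,T]}x'$ differs from this by at most $C\rho^2$. Hence there is $t_j\in[0,T]$ with $d(\varphi_{t_j}x',\varphi_jx)\le\rho$, and we may take $t_0=0$.

It follows that $d(\varphi_{t_j+1}x',\varphi_{t_{j+1}}x')\le C\rho$. Lemma 1(a) then forces $|t_{j+1}-t_j-1|\le C\rho$. So $d(\varphi_tx,\varphi_tx')\le CT\rho<\epsilon$ for all $t\in[0,T]$.

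Thus $x\mapsto(x,\varphi_Tx)$ maps a $(T,\epsilon)$-separated set to a $\rho^{\ell(1)+3}$-separated subset of $M\times M$. The bound follows. ∎

## 3. Regularity of solutions limits transverse growth

### 3.1 A point with contraction in both time directions

Fix $T\ge1$. For an invertible linear map $A$ put $\nu(A)=\max(\|A\|,\|A^{-1}\|)$. There are $x\in M$ and $t\in[0,T]$ with $\nu(\Pi_t(x))\ge D(T)$. By continuity, choose $s\in[0,t]$ with $\nu(\Pi_s(x))=D(T)^{1/2}$. Put
$$y=\varphi_sx,\qquad t_-=-s,\qquad t_+=t-s,\qquad y_\pm=\varphi_{t_\pm}y.$$

Since $\nu$ is submultiplicative, $\nu(\Pi_{t_\pm}(y))\ge D(T)^{1/2}$ for both signs. The determinants are bounded, so both maps have a singular value at most $CD(T)^{-1/(2n)}$.

For $w$ near $0$ define $\tau_\pm$ and $h_\pm$ by
$$\varphi_{t_\pm}\kappa_y(0,w)=\kappa_{y_\pm}(\tau_\pm(w),h_\pm(w)).$$
We have shown that there are unit vectors $v_\pm\in\mathbb R^{n-1}$ with
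$$|\partial_{v_\pm}h_\pm(0)|\le1/K,\qquad K=cD(T)^{1/(2n)},\quad c\le1.\tag{3}$$
Replacing $v_-$ by $-v_-$ if necessary, assume $v_+\cdot v_-\ge0$.

Our aim is to bound $K$. If $|t_+|<1$ or $|t_-|<1$, then $K\le C$. So assume $|t_\pm|\ge1$.

### 3.2 The test

Put $\xi=\pi(v_++v_-)/(1+v_+\cdot v_-)$. Then $\xi\cdot v_\pm=\pi$ and $|\xi|\le2\pi$.

Orthogonal projection to $T_yM$ gives coordinates near $y$. Taking a Taylor polynomial in these coordinates, we obtain a real polynomial $Y$ on $\mathbb R^d$, of degree at most two and with uniformly bounded coefficients, such that
$$Y(\kappa_y(t,w))=\xi\cdot w+O(|(t,w)|^3).$$
For $N\ge1$ define
$$f_N(x)=\sqrt N\,e^{N(iY(x)-|x-y|^2)},\qquad u_N=Gf_N,\qquad U_\pm(w)=u_N\big(\kappa_{y_\pm}(0,h_\pm(w))\big).$$
Then $\|f_N\|_{C^k}\le C_kN^{k+1}$ and $|\mu(f_N)|\le C$.

Let $m\ge1$ be an integer with $2m/N\le r_0/2$. Let $S_+$ and $S_-$ be independent random variables, each a sum of $m$ independent steps equal to $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. The vector $W=(S_+v_++S_-v_-)/N$ lies in the ball $\mathcal B=\{|w|\le2m/N\}$. Define
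$$\Lambda(g)=\mathbb E\big[(-1)^{S_++S_-}g(W)\big]=\mathbb E\big[e^{-iN\xi\cdot W}g(W)\big].$$

Each step contributes $-\frac14$ times a second difference with increment $v_\pm/N$. This operator has norm at most one for the supremum norm. Hence, for *either* choice of sign,
$$|\Lambda(g)|\le(2N)^{-2m}\sup_{\mathcal B}|\partial_{v_\pm}^{2m}g|.\tag{4}$$

**Lemma 2.** *Suppose that $h_\pm$ and $\tau_\pm$ are defined on $\mathcal B$, and that for some $\delta\in(0,1]$,*
$$|\varphi_t\kappa_y(0,w)-y|\ge\delta\qquad\text{for }w\in\mathcal B,\quad r_0/2\le|t|\le T+1.\tag{5}$$
*If $N\ge C(T/\delta)^3$, then*
$$|\Lambda(U_+)|+|\Lambda(U_-)|+|\Lambda(\tau_+)|+|\Lambda(\tau_-)|\ge c.$$
*The constants do not depend on $T$, $m$, $N$ or $\delta$.*

*Proof.* Apply (1) at $\kappa_y(0,w)$ with $a=t_--\tau_-(w)\le-\frac12$ and $b=t_+-\tau_+(w)\ge\frac12$. This gives
$$I(w):=\int_a^bf_N(\varphi_t\kappa_y(0,w))\,dt=U_+(w)-U_-(w)+\mu(f_N)\big(t_+-t_--\tau_+(w)+\tau_-(w)\big).$$
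Since $\Lambda$ kills constants, it suffices to show $|\Lambda(I)|\ge c$.

By (5), the times $|t|\ge r_0/2$ contribute at most $CT\sqrt Ne^{-N\delta^2}\le CNe^{-N^{1/3}}$ to $I$.

In the chart,
$$|\kappa_y(t,w)-y|^2=Q(t,w)+O(|(t,w)|^3),$$
where $Q$ is a quadratic form uniformly comparable to $|(t,w)|^2$. The left side is also at least $c|(t,w)|^2$. Substituting $t=s/\sqrt N$ therefore gives
$$e^{-iN\xi\cdot w}I(w)=\int_{\mathbb R}e^{-Q(s,\sqrt Nw)}\,ds+o(1)$$
as $N\to\infty$, uniformly in $w\in\mathcal B$ and in all the other data.

The last integral is positive, and it is at least $c$ when $\sqrt N|w|\le2$. Since $\mathbb E\,N|W|^2=m/N\le1$, the event $\sqrt N|W|\le2$ has probability at least $\frac34$. So $\operatorname{Re}\Lambda(I)\ge c$. ∎

### 3.3 The smooth case

**Proposition 3.** *If $r=\infty$ and $\liminf\ell(k)/k=0$, then $D(T)=T^{o(1)}$.*

*Proof.* Fix $k\ge2$. Put
$$m=\lfloor k/2\rfloor,\quad\ell=\max(\ell(0),\ell(k)),\quad Z=TD(T),\quad\delta=Z^{-B-1},\quad N=Z^{3B+10}.$$
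The exponent in the definition of $N$ does not depend on $k$. Let $T$ be large in terms of $k$.

For $w\in\mathcal B$ and $|t|\le T+1$, (2) gives $d(\varphi_t\kappa_y(0,w),\varphi_ty)\le CZm/N$. Together with Lemma 1(a), this shows that the hypotheses of Lemma 2 hold.

We have $K\le Z$. By (3) and Lemma 1(c), the following hold on $\mathcal B$:
$$|\partial_{v_\pm}h_\pm|\le K^{-1}+CZ^6m/N\le2K^{-1},$$
$$|\partial_{v_\pm}^jh_\pm|+|\partial_{v_\pm}^j\tau_\pm|\le C_kZ^{3j}\le C_kN^{j-1}K^{-j}\qquad(2\le j\le2m).$$

Interpolation between $C^0$ and $C^k$ gives $\|u_N\|_{C^p}\le C_kN^{p+\ell+1}$ for $0\le p\le k$. By the chain rule, $\partial_{v_\pm}^{2m}U_\pm$ is a sum of terms, each the product of a $p$-th derivative of $u_N$ and $p$ derivatives of $h_\pm$ of total order $2m$. Each term is at most
$$C_kN^{p+\ell+1}N^{2m-p}K^{-2m}.$$

Lemma 2 and (4) now give $c\le C_kN^{\ell+1}K^{-2m}$. That is,
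$$D(T)\le C_k\,(TD(T))^{\,n(3B+10)(\ell+1)/m}.$$
By hypothesis, the choice of $k$ can make the exponent arbitrarily small. ∎

### 3.4 The analytic case

**Proposition 4.** *If $r=\omega$, then $D(T)$ is bounded.*

*Proof.* For small $a>0$, let $\mathcal O_a$ be the Banach space of functions $f$ on $M$ such that all the functions $f\circ\kappa_x$ extend holomorphically to $\{\zeta\in\mathbb C^n:|\zeta|<a\}$ with a common bound. Let $\|f\|_a$ be the least such bound. Then $C^\omega(M)=\bigcup_a\mathcal O_a$.

The sets $\{f\in\mathcal O_a:\|Gf\|_{1/j}\le j\}$, for large integers $j$, are convex and symmetric, and they cover $\mathcal O_a$. They are closed, by Montel's theorem and uniqueness of the solution with mean zero. By Baire's theorem,
$$\text{for every small } a \text{ there is } a'>0 \text{ such that } G:\mathcal O_a\to\mathcal O_{a'}\text{ is bounded.}\tag{6}$$

The exponent in $f_N$ has nonpositive real part on $M$, so $\|f_N\|_a\le\sqrt Ne^{CaN}$. Applying (6) with arbitrarily small $a$ gives $\sup_M|u_N|\le e^{o(N)}$. Applying it with one fixed $a$ gives $\|u_N\|_{a_1}\le e^{CN}$, where $a_1$ and $C$ do not depend on $T$.

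We interpolate between these two bounds. For $|\zeta|<a_1/4$, apply the two-constants theorem to
$$z\mapsto u_N\circ\kappa_x\big(\operatorname{Re}\zeta+z\operatorname{Im}\zeta/|\operatorname{Im}\zeta|\big)$$
on the upper half-disc of radius $a_1/2$. The harmonic measure of the semicircle, seen from $i|\operatorname{Im}\zeta|$, is at most $C|\operatorname{Im}\zeta|$. Hence
$$|u_N\circ\kappa_x(\zeta)|\le\exp\big(C_1N|\operatorname{Im}\zeta|+o(N)\big)\qquad(|\zeta|<a_1/4),\tag{7}$$
with $C_1$ independent of $T$.

Now fix $T$. Choose $\rho>0$ so small that $h_\pm$ and $\tau_\pm$ extend holomorphically to $|w|\le3\rho$, with
$$|h_\pm|<a_1/4,\qquad|\tau_\pm|<r_0,\qquad|\partial_{v_\pm}h_\pm|\le2/K$$
there. Since $y$ is not periodic, we may also assume that (5) holds for all real $|w|\le\rho$ and some $\delta>0$. Put $m=\lfloor\rho N/e\rfloor$, so that $\mathcal B\subset\{|w|\le\rho\}$.

For $w\in\mathcal B$ and complex $|z|\le\rho$ we have $|\operatorname{Im}h_\pm(w+zv_\pm)|\le2\rho/K$. Also $(2N)^{-2m}(2m)!\,\rho^{-2m}\le e^{-2m}$. Cauchy's inequality, (4) and (7) give
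$$|\Lambda(U_\pm)|+|\Lambda(\tau_\pm)|\le\exp\big(-2\rho N/e+2C_1\rho N/K+o(N)\big).$$
Letting $N\to\infty$, Lemma 2 forces $K\le eC_1$. This bound does not depend on $T$. ∎

## 4. An almost equicontinuous time change

In §§4–5 we assume that one of the following holds.

- **(S)** $r=\infty$, and $D(T^2)=T^{o(1)}$ along a sequence $T\to\infty$.
- **(A)** $r=\omega$, and $D$ is bounded. Take any sequence $T\to\infty$.

Objects may depend on $T$. All statements are for sufficiently large $T$ in the sequence, and all bounds are uniform in the points and paths involved. To treat both cases together we use the following terms.

| | Case (S) | Case (A) |
|---|---|---|
| *moderate* | at most $T^{o(1)}$ in size | bounded |
| *negligible* | $O(T^{-c})$ for some $c>0$ | $o(1)$ |

A positive quantity is *large* if its reciprocal is negligible. Sums and products of moderate quantities are moderate. A moderate multiple or a fixed positive power of a negligible quantity is negligible.

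Besides these rules we use three facts, which follow from the hypothesis and §2.

- $R:=D(T^2)$ is moderate.
- If $L$ is large, then $\mathcal E(L)$ and $\delta(L)$ are negligible.
- If $1/\delta$ is moderate, then $\delta(L)\le\delta$ for some moderate $L$.

Following [RR], choose $C^r$ maps $\chi_1,\dots,\chi_{b_1}:M\to S^1$ representing a basis of $H^1(M;\mathbb Z)$. Write $X\chi_j=2\pi if_j\chi_j$ and replace $\chi_j$ by $\chi_je^{-2\pi iGf_j}$. Then, for a constant vector $\omega$, the products $\chi^k=\prod_j\chi_j^{k_j}$ satisfy
$$X\chi^k=2\pi i(k\cdot\omega)\chi^k\qquad(k\in\mathbb Z^{b_1}).$$
By minimality, $k\cdot\omega\ne0$ for $k\ne0$.

**Proposition 5.** *There are a continuous function $\rho:M\to[C^{-1},C]$, a moderate $H$, a negligible $\varepsilon$ and a large $S$ such that the time change $\psi_t$ of $\varphi_t$ with velocity $X/\rho$ satisfies*
$$d(\psi_tz,\psi_tz')\le H\,d(z,z')+\varepsilon\qquad(0\le t\le S).\tag{8}$$
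*If $b_1(M)>0$, one can take $\rho=1$.*

If $b_1>0$, the form $d\chi_1/(2\pi i\omega_1\chi_1)$ is invariant and equals $1$ on $X$. Hence $\|D\varphi_t\|\le CR$ for $|t|\le T$, and the proposition follows. **For the rest of this section assume $b_1(M)=0$.**

### 4.1 Sliding orbit segments

An *arc* $\gamma=(z,s)$, with $s\ge0$, is the orbit segment from $z$ to $\varphi_sz$. Its *duration* is $s$. If $\gamma'$ starts where $\gamma$ ends, $\gamma\gamma'$ denotes their concatenation.

Let $c:[0,1]\to M$ be a Lipschitz path starting at $z$, and let $|c|$ be its length. To *slide* $(z,s)$ along $c$, solve
$$\dot s=-\sigma_s(\dot c).$$
Denote the final duration by $P_c(s)$. Then $P_c$ is increasing and $P_c(0)=0$.

The equation says that the path $c_1=\varphi_{s(\cdot)}c(\cdot)$ of the endpoint satisfies $\alpha(\dot c_1)=\alpha(\dot c)$. This and (2) give the following properties, as long as durations stay below $T^2$.

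- The endpoint path has length $|c_1|\le CR|c|$.
- Sliding $\gamma\gamma'$ along $c$ slides $\gamma$ along $c$, and slides $\gamma'$ along the endpoint path of $\gamma$.
- Sliding along an orbit does not change the duration.
- $|\log P_c'(s)|\le CR|c|$.

Put $\eta=c_0/R$, with $c_0>0$ so small that the following hold whenever $|c|\le2\eta$ and $s\le10T$:
$$|P_c'(s)-1|\le CR|c|\le\tfrac12,\qquad|c_1|<\min_xd(x,\varphi_1x).\tag{9}$$

**Lemma 6.** *Let $\lambda$ and $1/\theta$ be moderate. There is a moderate $H$ such that, for $|c|\le\lambda$ and $s,s'\in[0,T]$,*
$$|P_c(s)-P_c(s')-(s-s')|\le\theta|s-s'|+H.$$
*There is also a negligible $\varepsilon>0$ such that $|P_c(s)-s|\le\varepsilon s+T^{1/20}$ for these $c$ and $s$.*

*Proof.* First let $|c|\le\eta$, $s\le4T$ and $\delta(L)\le\eta$. Let $z$ be the initial point of $c$. Extend $c$ by a path of length at most $\delta(L)$ to a path $\tilde c$ ending at $\varphi_tz$, for some $t\in[2,L+2]$.

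Sliding along $\tilde c$ moves the endpoint $\varphi_sz$ to $\varphi_{t+P_{\tilde c}(s)}z$. By (9), the continuous function $s\mapsto t+P_{\tilde c}(s)-s$ never equals $\pm1$. Its value at $0$ is $t\ge2$, so it stays positive. Thus $P_{\tilde c}(s)-s\ge-L-2$.

Choosing $t\in[-L-2,-2]$ instead gives the opposite inequality for another extension. For either extension, $|P_{\tilde c}(s)-P_c(s)|\le CR\delta(L)s$. Therefore
$$|P_c(s)-s|\le L+2+CR\delta(L)s.$$

Now cut a path of length at most $\lambda$ into $J=\lceil\lambda/\eta\rceil$ short pieces. If $JCR\delta(L)\le\theta/2\le\frac12$, iteration gives
$$|P_c(s)-s|\le\theta s+2J(L+2)\qquad(s\le T),$$
provided $2J(L+2)\le T$, so that durations stay below $4T$. A moderate $L$ gives the first assertion for $s'=0$. The choice $L=T^{1/30}$ gives the second assertion.

For $s>s'>0$, apply the case already proved to the subarc between times $s'$ and $s$. This subarc slides along a path of moderate length, at most $CR\lambda$. ∎

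From now on all durations are $O(T^{9/10})$. By Lemma 6 they remain below $T$ under all slides that occur.

### 4.2 The size of an arc

Fix $x_0\in M$, and for each $z$ choose a minimizing geodesic $c_z$ from $x_0$ to $z$. Put
$$\tau_b(z)=P_{c_z}(b),\qquad p(z,s)=P_{c_z}^{-1}(s).$$
Call $p(\gamma)$ the *size* of $\gamma$. Thus $(z,\tau_b(z))$ is the arc of size $b$ starting at $z$. The next lemma is the only place in this section where $b_1=0$ is used.

**Lemma 7.** *Sliding along a path of moderate length changes the size by a moderate amount. Consequently, if such a path $c$ goes from $z$ to $z'$, then $P_c(\tau_b(z))-\tau_b(z')$ is moderate.*

*Proof.* If $c$ is a loop with $|c|\le\eta$, then by (9) the function $P_c(s)-s$ never equals $\pm1$. It vanishes at $0$, so $|P_c(s)-s|<1$.

Next let $c$ and $c'$ be homotopic with fixed endpoints, by a homotopy $[0,1]^2\to M$ with bounded Lipschitz constant. Divide the square into a moderate number of small squares whose boundaries have images of length at most $\eta$. Pass from $c$ to $c'$ through monotone lattice paths, crossing one square at a time. Each crossing changes the duration just after that square by less than $1$. By Lemma 6 it changes the final duration by a moderate amount. So $P_c(s)-P_{c'}(s)$ is moderate.

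Fix a finite presentation of $\pi_1(M,x_0)$, with generators represented by smooth loops $e_1,\dots,e_l$. For a given $s$, put $m_i=P_{e_i}(s)-s$ and $m=\max_i|m_i|$. For a fixed word $e=e_{i_1}^{\epsilon_1}\cdots e_{i_k}^{\epsilon_k}$, Lemma 6 gives
$$P_e(s)-s=\sum_j\epsilon_jm_{i_j}+O(\theta m+H),$$
where the implied constant depends only on the word.

If $e$ is a relator, the left side is moderate. Since $b_1=0$, the linear forms $\sum_j\epsilon_jm_{i_j}$ attached to the relators have no common nonzero root. Hence $m\le C\theta m+H'$ with $H'$ moderate. Taking $\theta$ to be a small constant shows that $m$ is moderate.

By the Arzelà–Ascoli theorem and geodesic interpolation, every loop at $x_0$ of length at most $2\operatorname{diam}M+1$ is homotopic to one of finitely many words, by a homotopy with bounded Lipschitz constant. So $P_c(s)-s$ is moderate for all such loops.

Closing up a path with the geodesics $c_z$ and $c_{z'}$ now proves the first assertion for paths of length at most $1$. Subdivision proves it in general. The second assertion follows from Lemma 6. ∎

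**Lemma 8.** *For each constant $\theta>0$ there is a moderate $H$ such that*
$$|\tau_b(\varphi_az)-\tau_b(z)|\le\theta a+H\qquad(a,b\ge0).$$

*Proof.* Fix $b$. Write $\tau=\tau_b$ and $k(z,a)=a+\tau(\varphi_az)-\tau(z)$. Applying Lemma 7 to slides along unit pieces of an orbit gives a moderate $H_1$ with
$$|k(z,a)-k(z,a')|\le H_1(|a-a'|+1),\qquad k(z,0)=0.\tag{10}$$

Let $c$ be a minimizing geodesic from $z$ to any point $z'$, and put $a'=P_c(a)$. By Lemma 7 and compatibility with concatenation, up to moderate errors,
$$P_c(\tau(z))=\tau(z'),\qquad P_c\big(a+\tau(\varphi_az)\big)=a'+\tau(\varphi_{a'}z').$$
Lemma 6 with $\theta'=\theta/(2H_1)$ therefore gives a moderate $H'$ with
$$|k(z',a')-k(z,a)|\le\theta'|k(z,a)|+H',\qquad|a'-a|\le\theta'a+H'.$$
Combining this with (10), we get $|k(z',a)-k(z,a)|\le\theta a+H''$ with $H''$ moderate.

If $\tau(z')$ is within $1$ of $\sup\tau$, then $k(z',a)\le a+1$. If it is within $1$ of $\inf\tau$, then $k(z',a)\ge a-1$. Using both choices of $z'$ proves the lemma. ∎

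### 4.3 An almost additive function of arcs

Define an operation on nonnegative sizes by
$$a*b=a+\tau_b(\varphi_ax_0).$$
Then $a*0=0*a=a$. Fix $\theta=1/100$. There is a moderate $H\ge1$ such that
$$|p(z,s)-p(z,s')-(s-s')|\le\theta|s-s'|+H,\tag{11}$$
$$|a*b-a'*b'-(a-a')-(b-b')|\le\theta(|a-a'|+|b-b'|)+H,\tag{12}$$
$$|p(\gamma\gamma')-p(\gamma)*p(\gamma')|\le H,\tag{13}$$
$$|(a*b)*c-a*(b*c)|\le H.\tag{14}$$

Indeed, (11) and (12) follow from Lemmas 6 and 8. For (13), slide the initial point of $\gamma\gamma'$ to $x_0$ along the chosen geodesic and apply Lemma 7 to $\gamma'$. For (14), apply (13) and (12) to three consecutive arcs of sizes $a,b,c$, and enlarge $H$.

By (12), the operation $*$ is monotone in both variables up to an error $H$. For a size $a$, write $a_0=a$ and $a_{j+1}=a_j*a_j$. Then $a_j\le2.1^j(a+H)$.

**Lemma 9.** *If $a,b\le T^{1/3}$, then $|a*b-b*a|\le CH$.*

*Proof.* Put $[a,b]=a*b-b*a$. By (14),
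$$[a*a,b]=\big(a*(a*b)-a*(b*a)\big)+\big((a*b)*a-(b*a)*a\big)+O(H).$$
By (12), each of the two differences is within $\theta|[a,b]|+H$ of $[a,b]$. The same argument applies to the second variable. Hence
$$|[a_1,b_1]|\ge3.9\,|[a,b]|-CH.$$

Iterate up to the largest $j$ with $2.1^j\le T^{1/2}$. All sizes remain $O(T^{5/6})$, and we obtain
$$|[a,b]|\le CH+C(2.1/3.9)^jT^{1/3}.$$
Since $(2.1/3.9)^j=O(T^{-2/5})$, the last term is bounded. ∎

Consequently, *two products of the same list of at most six factors, each at most $T^{1/4}$, differ by at most $CH$, whatever their order and bracketing.*

Give the space of arcs the Finsler metric $|\dot z|+|\dot s+\sigma_s(\dot z)|$. A slide along $c$ has length $|c|$ in this metric.

**Lemma 10.** *There are a large $S$, a moderate $H_*\ge1$ and a function $q$ on $M\times[0,S]$ that is $H_*$-Lipschitz for this metric and satisfies*
$$|q(\gamma\gamma')-q(\gamma)-q(\gamma')|\le H_*,\qquad C^{-1}s-H_*\le q(z,s)\le Cs+H_*.\tag{15}$$

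*Proof.* We homogenize by repeated doubling, as one does for quasimorphisms. Choose $J$ with $T^{1/10}\le2^J<2T^{1/10}$, and set
$$q_0(a)=2^{-J}a_J\qquad(0\le a\le T^{1/10}).$$
All factors occurring below are smaller than $T^{1/4}$.

*Step 1. For $x,a,b\le T^{1/10}$ and $u=|x-a*b|+H$, we have*
$$|x_J-a_J*b_J|\le C2^Ju.\tag{16}$$

Let $C_2$ be a large constant. Put $L_0=C_2u$ and $L_{j+1}=2L_j+C_2H$. Let $g^{(j)}$ be the infimum of the sizes of arcs of duration $L_j$. An arc of duration $L_{j+1}$ splits into arcs of durations $L_j$, $L_j$ and $C_2H$. So (11)–(13) give
$$g^{(0)}\ge\tfrac12C_2u,\qquad g^{(j+1)}\ge g^{(j)}*g^{(j)}+\tfrac12C_2H,\qquad g^{(j)}\le C2^ju.$$

We claim that, for $0\le j\le J$,
$$x_j\le(a_j*b_j)*g^{(j)},\qquad a_j*b_j\le x_j*g^{(j)}.$$
For $j=0$ this follows from (12). If the first inequality holds at step $j$, then squaring and rearranging gives
$$x_{j+1}\le(a_{j+1}*b_{j+1})*(g^{(j)}*g^{(j)})+CH\le(a_{j+1}*b_{j+1})*g^{(j+1)}.$$
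The constant in the middle does not depend on $C_2$, so the last step holds when $C_2$ is large. The second inequality propagates in the same way. The claim at $j=J$, together with (12), gives (16).

*Step 2. If $a\ge4C_2H$, then $q_0(a)\ge a/5$.*

Put $L_0'=a/2$ and $L_{j+1}'=2L_j'-C_2H$, so that $L_j'\ge2^ja/4$. We claim that every arc of duration $L_j'$ has size at most $a_j$. For $j=0$ this follows from (11). For the inductive step, prolong an arc of duration $L'_{j+1}$ by time $C_2H$, cut the result in half, and use (11)–(13). At $j=J$ we get $a_J\ge0.99L_J'-H\ge2^Ja/5$.

*Step 3. Almost additivity.*

Taking $b=0$ in (16) gives
$$|q_0(x)-q_0(a)|\le C(|x-a|+H).\tag{17}$$
In particular $q_0(b)\le C(b+H)$.

The second part of Lemma 6 gives $|a_J*b_J-a_J-b_J|\le\varepsilon b_J+T^{1/20}$. So if $|x-a*b|\le H$, then (16) yields
$$|q_0(x)-q_0(a)-q_0(b)|\le CH+C\varepsilon b.$$
Let $S=\frac12\min(\varepsilon^{-1},T^{1/10})$, which is large. By (11), (13) and Step 2, the function $\tilde q=q_0\circ p$ satisfies (15) on $M\times[0,S]$, with $CH$ in place of $H_*$.

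*Step 4. Regularization.*

Consider a path in $M\times[0,S]$ of Finsler length at most $\eta$. By Gronwall's inequality, its final duration differs by at most $2\eta$ from that of the slide along its projection to $M$. By Lemma 7, (11) and (17), $\tilde q$ changes by a moderate amount along it.

Subdividing longer paths gives
$$|\tilde q(\gamma)-\tilde q(\gamma')|\le H'(\operatorname{dist}(\gamma,\gamma')+1)$$
with $H'$ moderate, where dist is the Finsler distance in $M\times[0,S]$. The function
$$q(\gamma)=\inf_{\gamma'}\big(\tilde q(\gamma')+H'\operatorname{dist}(\gamma,\gamma')\big)$$
is $H'$-Lipschitz and lies within $H'$ of $\tilde q$. ∎

### 4.4 Proof of Proposition 5

We average $q$ to make its failure of additivity negligible. Put $S_1=S/10$, and for $0\le s\le2S^{1/4}$ define
$$\Theta(z,s)=\frac1{S_1}\int_{S_1}^{2S_1}\big(q(z,v)-q(\varphi_sz,v-s)\big)\,dv.$$
By (15), the integrand is within $H_*$ of $q(z,s)$.

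The difference $\Theta(z,s+s')-\Theta(z,s)$ is the average defining $\Theta(\varphi_sz,s')$, with the interval of integration shifted by $s$. Hence
$$\Theta(z,s+s')=\Theta(z,s)+\Theta(\varphi_sz,s')+O(S^{-1/2})\qquad(s,s'\le S^{1/4}).\tag{18}$$

The function $\Theta$ is $CH_*$-Lipschitz in $s$. We claim also that, for a path $c$ from $z$ to $z'$ with $|c|\le\eta$,
$$|\Theta(z',P_c(s))-\Theta(z,s)|\le CH_*R|c|\qquad(s\le S^{1/4}).\tag{19}$$
To see this, note that $\Theta(z,s)-q(z,s)$ is the average over $v$ of
$$q(z,v)-q(\varphi_sz,v-s)-q(z,s).$$
This expression is at most $H_*$ in absolute value. It changes by at most $CH_*R|c|$ when $(z,s,v)$ is replaced by $(z',P_c(s),P_c(v))$, because all three arcs slide along paths of length at most $CR|c|$. By (9), the substitution $v\mapsto P_c(v)$ has derivative $1+O(R|c|)$ and moves the limits of integration by $O(R|c|S_1)$. This proves (19).

Take $L=C_3H_*$ with $C_3$ a large constant, and put $\rho(z)=\Theta(z,L)/L$. This function is continuous, and $C^{-1}\le\rho\le C$ by (15). Also put
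$$g(z)=\frac1L\int_0^L\Theta(z,v)\,dv.$$
By (19), (9) and the Lipschitz bound in $s$, the function $g$ has a moderate Lipschitz constant.

For $s\le S^{1/5}$, two applications of (18) give
$$\begin{aligned}\mathbf t(z,s):=\int_0^s\rho(\varphi_vz)\,dv&=\frac1L\int_0^L\big(\Theta(z,s+v)-\Theta(z,v)\big)\,dv+O(S^{-1/4})\\&=\Theta(z,s)+g(\varphi_sz)-g(z)+O(S^{-1/4}).\end{aligned}$$
The time change is defined by $\psi_{\mathbf t(z,s)}z=\varphi_sz$.

Let $0\le t\le S^{1/6}$ and $d(z,z')\le\eta$. Choose $s$ with $\mathbf t(z,s)=t$, and slide $(z,s)$ along a minimizing geodesic to an arc $(z',s')$. Then
$$d(\varphi_sz,\varphi_{s'}z')\le CR\,d(z,z'),\qquad|\mathbf t(z',s')-t|\le H\,d(z,z')+CS^{-1/4}$$
for a moderate $H$. Since $\psi$ has bounded speed, (8) follows with $S^{1/6}$ in place of $S$. For $d(z,z')>\eta$, (8) holds as soon as $H\ge\operatorname{diam}(M)/\eta$. ∎

## 5. The eigenfunctions separate points

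We keep assumption (S) or (A), and allow any value of $b_1$.

**Proposition 11.** *A smooth function orthogonal in $L^2(\mu)$ to all $\chi^k$, $k\in\mathbb Z^{b_1}$, is zero.*

When $b_1=0$, the only $\chi^k$ is the constant $1$. So the proposition says in particular that $b_1>0$.

*Proof.* Suppose $f_0\ne0$ is such a function. It is nonconstant. Constants in this proof may depend on $f_0$.

Take $\rho$, $\psi$ and $S$ from Proposition 5. The flow $\psi$ preserves $\nu=\rho\mu/\mu(\rho)$. Put $f=f_0-\nu(f_0)$. Norms and inner products below are those of $L^2(\nu)$, so $c\le\|f\|\le C$.

If $b_1>0$, then $\psi=\varphi$, $\nu=\mu$ and $f=f_0$. Thus in all cases each $\chi^k$ is an eigenfunction of $\psi$ orthogonal to $f$.

*Step 1. An approximate eigenfunction.*

By (8), $M$ has a Borel partition into a moderate number $N$ of sets, on each of which every $f\circ\psi_t$ with $0\le t\le S$ oscillates by at most $\|f\|/2$. Let $P$ be the orthogonal projection onto the corresponding step functions. Define
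$$\Gamma=\frac1S\int_0^S\langle\,\cdot\,,f\circ\psi_t\rangle\,f\circ\psi_t\,dt,\qquad w_E=\frac1S\int_0^Se^{-iEt}f\circ\psi_t\,dt.$$

We have $\operatorname{tr}(P\Gamma)\ge\frac34\|f\|^2$, and $P$ has rank at most $N$. If $m_f$ is the spectral measure of $f$, the Cauchy–Schwarz inequality gives
$$\frac{\|f\|^4}{2N}\le\|\Gamma\|_{HS}^2=\frac1{S^2}\int_0^S\!\!\int_0^S|\langle f\circ\psi_t,f\circ\psi_{t'}\rangle|^2\,dt\,dt'=\int\|w_E\|^2\,dm_f(E).$$
So for some real $E$, the function $w=w_E$ has $1/\|w\|$ moderate. By construction, $w$ is orthogonal to every $\chi^k$, and
$$\sup|w\circ\psi_t-e^{iEt}w|\le CS^{-1/2}\qquad(|t|\le\sqrt S).\tag{20}$$

*Step 2. Its modulus is almost constant.*

Call a continuous function $g$ *regular* if $|g(z)-g(z')|\le H\,d(z,z')+\varepsilon$ for some moderate $H$ and negligible $\varepsilon$. By (8), $w$ is regular. We need the following fact.

> $(*)$ If $g$ is regular and $\sup|g\circ\psi_t-g|$ is negligible, uniformly for $|t|\le\sqrt S$, then $\sup|g-\mu(g)|$ is negligible.

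Indeed, $g$ is negligibly close to its Birkhoff average for $\varphi$ over time $L=\sqrt S/C$. Its real and imaginary parts lie within $\varepsilon$ of $H$-Lipschitz functions. So that average is within $C(H\mathcal E(L)+\varepsilon)$ of $\mu(g)$.

Applying $(*)$ to $|w|$, we find that $|w|$ is negligibly close to a constant $a>0$ with $1/a$ moderate. In particular $w$ has no zeros, and $w/|w|$ is regular.

*Step 3. Its phase is almost an eigenfunction $\chi^k$.*

The map $w/|w|$ is homotopic to some $\chi^k$. By regularity, its winding number along each fixed loop is moderate. Hence $|k|$ is moderate, and so is the Lipschitz constant of $\chi^k$.

Thus $v=\chi^{-k}w/|w|$ is regular and has the form $e^{i\vartheta}$ with $\vartheta:M\to\mathbb R$ continuous. Put $E'=E-2\pi k\cdot\omega$. By (20), for $|t|\le\sqrt S$ the function
$$\vartheta\circ\psi_t-\vartheta-E't$$
is negligibly close to $2\pi\mathbb Z$. It is continuous in $t$ and vanishes at $t=0$, so it is negligible. Integrating it against $\nu$ at $t=\sqrt S$ shows that $E'\sqrt S$ is negligible.

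Now $(*)$ applies to $v$. Hence $w\chi^{-k}$ is negligibly close to a constant of modulus $a$. Since $1/a$ is moderate, this contradicts $\int w\chi^{-k}\,d\nu=0$. ∎

**Proposition 12.** *Under (S) or (A), the map $\chi=(\chi_1,\dots,\chi_{b_1}):M\to\mathbb T^{b_1}$ is a $C^r$ diffeomorphism taking $X$ to the constant field $\omega$.*

*Proof.* The map $\chi$ intertwines $\varphi_t$ with the linear flow of $\omega$. That flow is minimal, so $\chi$ is onto. The set where $d\chi$ is not surjective is closed and invariant, and by Sard's theorem it is not all of $M$. By minimality it is empty.

Thus $\chi$ is a proper submersion. The conditional expectation $\mathbb E_\mu(f\mid\chi)$ of a smooth function $f$ is given by integration over the fibres, so it is smooth. The difference $f-\mathbb E_\mu(f\mid\chi)$ is orthogonal to all $\chi^k$, and hence vanishes by Proposition 11.

Every smooth function is therefore constant on the fibres of $\chi$. So $\chi$ is a bijective $C^r$ submersion, and hence a $C^r$ diffeomorphism. ∎

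## 6. Proofs of the main results

**Proof of Theorem A.** The implication 1⇒2 is the classical Fourier series estimate. The implication 2⇒3 is trivial, and 3⇒4 is Proposition 3.

Condition 4 gives (S), so Proposition 12 conjugates $X$ to a constant field $\omega$. For $k\ne0$ we have $G\chi^k=\chi^k/(2\pi i\,k\cdot\omega)$. Hence $|k\cdot\omega|^{-1}\le C|k|^{\ell(0)}$, and $\omega$ is Diophantine. ∎

**Proof of Theorem B.** If $X$ is $C^\omega$-cohomology-free, then Proposition 4 gives (A), and Proposition 12 gives the analytic conjugacy.

For every small $a>0$ we have $\|\chi^k\|_a\le e^{Ca|k|}$. So (6) gives $|k\cdot\omega|^{-1}\le C_ae^{Ca|k|}$, which is the stated arithmetic condition. Conversely, under that condition, division by $k\cdot\omega$ preserves exponential decay of Fourier coefficients. ∎

**Proof of Corollary C.** (a) The field $X$ is globally hypoelliptic: a distribution $U$ is smooth whenever $\mathcal L_XU$ is smooth. On a closed connected orientable manifold, every such field is $C^\infty$-cohomology-free ([GW, CC]; see [Fo, §3]).

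Identify distributions with generalized functions by means of $\mu$. Since $\int(Gf)g\,d\mu=-\int f\,(Gg)\,d\mu$, the operator $G$ extends continuously to distributions, and still satisfies $XGf=f-\mu(f)$. By hypothesis it maps $H^s$ into $H^{s-r}$ for large $s$. This map is bounded by the closed graph theorem. By Sobolev embedding $G$ is tame, so Theorem A applies.

(b) Consider the suspension $(M\times\mathbb R)/\big((x,t+1)\sim(Fx,t)\big)$ with $X=\partial_t$. Given a function $f$ on it, solve
$$u_0\circ F-u_0=\int_0^1f(\cdot,t)\,dt-c,$$
and put
$$u(x,t)=u_0(x)+\int_0^t(f(x,s)-c)\,ds.$$
Then $u$ is well defined on the suspension, and $Xu=f-c$. It satisfies tame estimates in the smooth case and is analytic in the analytic case.

By Theorem A or B, the suspension is a minimal linear flow on a torus. The eigenfunction $e^{2\pi it}$ is then a constant multiple of a character. Its level set $M\times\{0\}$ is connected, so it is a coset of a subtorus, on which $F$ acts by translation. In the smooth case, applying the assumed estimate to characters shows that this translation is Diophantine. ∎
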